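\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\ov}{\overline}
\newcommand{\bs}{\backslash}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
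\numberwithin{equation}{section}

\begin{document}

\title{Bessel Distributions and Ramanujan Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasi-split group over a $p$-adic field. We give a short proof that the Bessel distribution of every irreducible generic representation of $G$ is regular. For split groups this is a recent theorem of Cai, Chai, Liu and Yang. Our proof needs neither germ expansions nor bounds for individual Kloosterman sums: a Kloosterman integral is dominated in mean square by Ramanujan integrals, and most of these vanish.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection{Bessel distributions}
Let $F$ be a finite extension of $\BQ_p$ and $G$ a connected quasi-split reductive group over $F$. Fix a Borel subgroup $B=AN$ and a generic character $\psi$ of its unipotent radical $N$. Write $\Omega$ for the open Bruhat cell and $\CS(G)=C_c^\infty(G)$. Let $\pi$ be an irreducible smooth $\psi$-generic representation of $G$, and choose nonzero functionals
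\[\ell_1\in\Hom_N(\pi,\psi),\qquad \ell_2\in\Hom_N(\pi^\vee,\psi^{-1}).\]
For $f\in\CS(G)$, the linear form $v^\vee\mapsto\int_G f(g)\ell_2(\pi^\vee(g^{-1})v^\vee)\,dg$ on $\pi^\vee$ is smooth, so it is given by a vector $v_f$ of $\pi$. The \emph{Bessel distribution} of $\pi$ is $B_\pi(f)=\ell_1(v_f)$. It is called \emph{regular} if
\[B_\pi(f)=\int_G j_\pi(g)f(g)\,dg,\qquad f\in\CS(G),\]
for a function $j_\pi$, necessarily unique, which is smooth on $\Omega$ and locally integrable on $G$. This is the Whittaker counterpart of Harish-Chandra's theorem on characters \cite{HC99}.

Baruch proved that $B_\pi$ is a smooth function on $\Omega$ \cite{Ba01}, and that it is regular for $\GL_2$ and $\GL_3$ \cite{Ba97,Ba04}. Miao treated $\GL_n(\BQ_p)$ \cite{Mia24}. The split case was announced in the preprint \cite{Chai16}, but later papers, including \cite{CCL26}, treat it as open.

\subsubsection{Kloosterman sums}
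The main theorem of Cai--Chai--Liu \cite[Theorem 1.2]{CCL26} says that regularity holds for a split group as soon as suitable Kloosterman sums on all its standard Levi subgroups satisfy a power-saving bound. They verify this hypothesis in types $A$ and $C_2$ \cite[Theorem 1.3]{CCL26}. Their reduction rests on a Shalika germ expansion. It also uses the count of Kloosterman sets in \cite{DR98}, the description of $B_\pi|_\Omega$ in \cite{Ba01,LM13,Chai19}, and the vanishing theorems of \cite{AGS15,AGK15} for distributions supported outside $\Omega$.

The hypothesis has since been proved for all split groups, in two steps. Cai--Liu--Yang--Yang \cite{CLYY26} use Stevens' method \cite{Ste87} and the Weil bound to reduce it to a counting problem in Pl\"ucker coordinates. Cai--Chai--Liu--Yang \cite{CCLY26} solve that problem by continuing a height zeta function with the Casselman--Shalika formula. Together, the three papers give regularity for every split group \cite[Theorem 1.2]{CCLY26}.

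\subsubsection{Main results}
We give a direct proof, which also covers groups that are not split.

\begin{thm}[Theorem \ref{thm-main}]\label{thm-intro}
Let $G$ be quasi-split over $F$ and let $\psi$ be any generic character of $N$. Then $B_\pi$ is regular for every irreducible smooth $\psi$-generic representation $\pi$ of $G$.
\end{thm}

This contains Theorems 1.2 and 1.3 of \cite{CCL26}, the former with its hypothesis removed, and Theorem 1.2 of \cite{CCLY26}. We do not reprove the germ expansion or the pointwise bounds for Kloosterman sums in those papers; the proof does without them.

Besides the structure theory of $G$ and the uniqueness of Whittaker functionals, we quote two results. One is the convergence of the standard intertwining integral (Theorem \ref{thm-HC}). The other is the Lapid--Mao formula for $\ell_1\otimes\ell_2$ in terms of matrix coefficients (Theorem \ref{thm-LM}). The second is used only at the end, to identify a function already shown to be locally integrable.

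\subsubsection{The local integrability}
The cancellation we use is visible in the classical case.

\begin{example}
Let $c=p^r$ with $r\geq1$, and put $S(m,x;c)=\sum_{y\in(\BZ/c\BZ)^\times}e^{2\pi i(my^{-1}+xy)/c}$. By orthogonality,
\[\sum_{x \bmod c}|S(1,x;c)|^2=\sum_{x \bmod c}|S(0,x;c)|^2.\]
The Ramanujan sum $S(0,x;c)$ vanishes unless $p^{r-1}\mid x$. If the remaining $p$ terms are estimated trivially, we find that $S(1,x;c)$ has mean square at most $pc$, against the trivial bound $c^2$.
\end{example}

In general, let $W$ be a Whittaker function of $\pi$ with $W(1)\neq0$, and let $N_1\subset N_2\subset\cdots$ be compact open subgroups exhausting $N$. Up to a scalar, $B_\pi$ is the weak limit of the functions
\[W_i(g)=\int_{N_i}W(gn)\psi^{-1}(n)\,dn.\]
We prove that, for a suitable $W$, they converge locally in $L^1$. Moving $g$ along a small piece of a one-dimensional torus has the effect of dilating $\psi$. As in the example, the mean square over these dilations is bounded by a mean square of Ramanujan integrals (Proposition \ref{prop-mean}). When $g$ is near the boundary of $\Omega$, only a small proportion of these are nonzero (Proposition \ref{prop-vanish}). The bound is uniform in $i$, so no distribution supported on the boundary can appear in the limit.

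Several ingredients come from earlier work. Averaging over a compact torus is Stevens' idea \cite{Ste87}, although we take a second moment where he applies the Weil bound. The comparison of mean squares is the classical majorant principle \cite[Chapter 7]{Mon94}. Jacquet integrals are averaged over the additive character, in order to bound volumes in $N$, in \cite[Lemma 6.3.1]{SV17}, \cite[Appendix B]{BP20} and \cite{CCLY26}. In particular, Proposition \ref{prop-vanish} corresponds to the degree bound that \cite{CCLY26} reads off from the Casselman--Shalika formula. Lemma \ref{lem-CS} is due to Casselman and Shalika \cite{CS80}, and Lemma \ref{lem-support} is a version of the support theorems of Baruch \cite{Ba05} and Lapid--Mao \cite{LM13}; we include proofs of both. Theorem \ref{thm-LM} was applied to $B_\pi|_\Omega$ by Chai \cite[Section 3]{Chai16}.

\subsubsection{Future directions}
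The proof shows that $j_\pi$ is locally in $L^r$ for $r<2h/(2h-1)$, where $h$ is the sum of the heights of the positive roots (Remark \ref{rem-Lr}). For $\SL_2$ this is the range $r<2$. We do not know whether that range is valid for every $G$. Archimedean fields are not considered here.

\section{Kloosterman integrals}

In this section we show that truncated Kloosterman integrals converge locally in $L^1$.

\subsection{The statement}

\subsubsection{}
Algebraic groups are identified with their $F$-points. Theorem \ref{thm-intro} is trivial for tori, so we assume $N\neq1$. Here $A$ is a maximal torus and $\ov B=A\ov N$ is the opposite Borel subgroup. Let $w\in N_G(A)$ represent the longest Weyl element. Then $(b,n)\mapsto bwn$ is a homeomorphism from $B\times N$ onto $\Omega$, and $G-\Omega$ has measure zero. Fix a compact open subgroup $K$ with $G=BK$, and fix Haar measures. Let $\CO$ be the ring of integers of $F$ and $\fp$ its maximal ideal.

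Let $\Delta\subset\Phi^+$ be the simple and the positive roots of $A$ over $\ov F$, and extend $|\cdot|$ to $\ov F$. Put
\[h=\sum_{\beta\in\Phi^+}\hgt(\beta).\]
We have $N/[N,N]=\bigoplus_\alpha F_\alpha$, where $\alpha$ runs over $\Delta$ up to Galois conjugacy, $F_\alpha$ is the field of definition of $\alpha$, and $a\in A$ acts on $F_\alpha$ by $\alpha(a)$. If $G$ is split, each $F_\alpha$ is $F$. That $\psi$ is generic means that it is nontrivial on every summand.

For $x\in F$, let $\psi_x$ be the character of $N$ obtained by composing $\psi$ with multiplication by $x$ on $N/[N,N]$. Thus $\psi_1=\psi$ and $\psi_{x+y}=\psi_x\psi_y$. Half the sum of the positive coroots is an $F$-rational cocharacter $\rho^\vee$ of the adjoint group. For $x\in F^\times$, it defines an automorphism $\theta_x=\Ad(\rho^\vee(x))$ of $G$, which fixes $A$ and multiplies the root space of any root $\beta$ by $x^{\hgt(\beta)}$. Hence
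\[\psi_x=\psi\circ\theta_x.\]

\subsubsection{}
Every compact subset of $N$ generates a relatively compact subgroup. We can therefore fix compact open subgroups $N_1\subset N_2\subset\cdots$ with union $N$, each stable under $\theta_x$ for all $x\in\CO^\times$. If $\varphi$ is a locally constant function on $G$ with values in a complex vector space, put
\[\varphi_i(g)=\int_{N_i}\varphi(gn)\psi^{-1}(n)\,dn.\]
This function is locally constant, and
\begin{equation}\label{eq-average}
\varphi_i(gn)=\psi(n)\varphi_i(g)\quad(n\in N_i),\qquad (\varphi_i)_j=\Vol(N_i)\,\varphi_j\quad(j\geq i).
\end{equation}

For the rest of this section, fix a set $C=NC_0$ with $C_0=C_0K$ compact. Fix also a bounded complex function $\phi$ on $G$ which vanishes outside $C$ and is right invariant under an open subgroup. Its \emph{Kloosterman integral} is
\[I(g)=\int_N\phi(gn)\psi^{-1}(n)\,dn,\qquad g\in\Omega.\]
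The usual Kloosterman integral of $f\in\CS(G)$ is the case $\phi(g)=\int_Nf(u^{-1}g)\psi(u)\,du$.

\begin{thm}\label{thm-L1}
The function $I$ is smooth on $\Omega$ and locally integrable on $G$. On each compact subset of $\Omega$ we have $\phi_i=I$ for large $i$, and for each compact $Q\subset G$,
\[\lim_{i\to\infty}\int_Q|\phi_i(g)-I(g)|\,dg=0.\]
\end{thm}

The proof is in Section \ref{sec-proof}. Constants implied by $\ll$ and $\asymp$ may depend on the fixed data and on $\varepsilon$.

\subsection{The trivial bound}

Let $P=MU$ be a standard parabolic subgroup, with opposite $\ov P$. Write $\fg,\fn,\fu$ for the Lie algebras of $G,N,U$, and $\delta_P(p)=|\det\Ad(p)|_\fu|$. Define a continuous function on $G$ by
\[D_P(g)=\Big|\det\Big(\fu\xrightarrow{\ \Ad(wg^{-1})\ }\fg\longrightarrow\fg/\Lie(\ov P)=\fu\Big)\Big|.\]
Since $wNw^{-1}=\ov N$ acts unipotently on $\fg/\Lie(\ov P)$, we have
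\begin{equation}\label{eq-D}
D_P(pgn)=\delta_P(p)^{-1}D_P(g)\quad(p\in P,\ n\in N),\qquad D_P(w)=1.
\end{equation}
Likewise, $D_P$ is right invariant under $A\cap K$. Put $D=D_B$. A nontrivial Weyl element makes some positive root negative, so $D$ vanishes exactly on $G-\Omega$. For $\SL_2$, $D(g)$ is the square of the absolute value of the lower left entry of $g$.

Extend $\delta=\delta_B$ to $G$ by $\delta(bk)=\delta(b)$ for $k\in K$. Note that $\delta\asymp1$ on $C$. Let $e$ span the line $\bigwedge^{\dim N}\fn$ in the representation $\bigwedge^{\dim N}\fg$. For a $K$-invariant norm with $\|e\|=1$, we have
\begin{equation}\label{eq-norm}
\delta(g)^{-1}=\|g^{-1}e\|.
\end{equation}
The following result is the convergence of the spherical intertwining integral in the positive chamber.

\begin{thm}[Harish-Chandra; see Proposition IV.2.1 in \cite{Wal03}]\label{thm-HC}
For every $\varepsilon>0$,
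\[\int_N\delta(wn)^{1/2+\varepsilon}\,dn<\infty.\]
\end{thm}

\begin{lem}\label{lem-trivial}
Let $\varepsilon>0$.
\begin{enumerate}
\item For $g\in\Omega$ we have $\int_N1_C(gn)\,dn\ll D(g)^{-1/2-\varepsilon}$.
\item The function $D^{-1/2+\varepsilon}$ is locally integrable on $G$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $g\in bwN$ with $b\in B$, so that $D(g)=\delta(b)^{-1}$. As $1_C\ll\delta^{1/2+\varepsilon}$, the integral is
\[\ll\delta(b)^{1/2+\varepsilon}\int_N\delta(wn)^{1/2+\varepsilon}\,dn\ll D(g)^{-1/2-\varepsilon}.\]

(2) By $G=BK$ and \eqref{eq-D}, it suffices to integrate over $K$. The function $\xi=\delta^{1/2+\varepsilon}D^{-1/2+\varepsilon}$ satisfies $\xi(bg)=\delta(b)\xi(g)$, so it is a density on $B\bs G$. Its integral can be computed on $K$ or on $wN$. Thus, for a constant $c>0$,
\[\int_KD(k)^{-1/2+\varepsilon}\,dk=\int_K\xi(k)\,dk=c\int_N\xi(wn)\,dn=c\int_N\delta(wn)^{1/2+\varepsilon}\,dn<\infty.\qedhere\]
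\end{proof}

So we only need to improve on (1) by some positive power of $D$, and only on average.

\subsection{Ramanujan integrals}

The \emph{Ramanujan integrals} of $C$ are
\[R(g,x)=\int_N1_C(gn)\psi_x^{-1}(n)\,dn,\qquad g\in\Omega,\quad x\in F.\]
They converge absolutely by Lemma \ref{lem-trivial}(1).

\begin{prop}\label{prop-vanish}
If $g\in\Omega$, $0<|x|\leq1$ and $R(g,x)\neq0$, then $|x|\ll D(g)^{1/(2h)}$.
\end{prop}

We deduce this from a qualitative lemma; compare \cite[Lemma 2.2]{CS80} and \cite[Section 2]{LM15}.

\begin{lem}\label{lem-CS}
Let $P=MU$ be a standard parabolic subgroup and $K'$ a compact open subgroup of $G$. For all large $i$, depending only on $P$ and $K'$, the following holds. If $\varphi$ is any function on $U\bs G/K'$ with values in a complex vector space, then $\varphi_i$ vanishes outside $PwN_i$.
\end{lem}

\begin{proof}
It suffices to treat the function $\varphi(g)=[UgK']$ with values in the vector space with basis $U\bs G/K'$, since any other is obtained by composing it with a linear map. The group $P$ acts on this space, and $\varphi(pg)=p\varphi(g)$. So the set where $\varphi_i\neq0$ is closed and left $P$-stable. We view it as a compact subset $S_i$ of $P\bs G$. By \eqref{eq-average}, $S_j\subset S_iN_j$ for $j\geq i$.

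Consider the finitely many Bruhat cells $Y=P\bs PyN$, with $y\in N_G(A)$, in order of increasing dimension. Assume inductively that some $S_i$ misses $\ov Y-Y$. Then $S_i\cap Y$ is compact, so it lies in $P\bs PyN_j$ for all large $j$. Hence
\[S_j\cap Y\subset P\bs PyN_j\qquad\text{for all large }j.\]

Suppose $Y$ is not the open cell. Then $yNy^{-1}\not\subset\ov P$, so $y$ conjugates the root subgroup of some simple relative root into $U$. As $\psi$ is generic, there is $n_0\in N\cap y^{-1}Uy$ with $\psi(n_0)\neq1$. Once $n_0\in N_j$, we have
\[\varphi_j(y)=\varphi_j(yn_0)=\psi(n_0)\varphi_j(y).\]
So $\varphi_j$ vanishes at $y$, and therefore on $PyN_j$. Thus $S_j$ misses $Y$ for all large $j$, and the induction continues. The last cell is the open one. For it we take $y=w$, and the displayed inclusion proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-vanish}]
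Choose a compact open subgroup with an Iwahori factorization $K'=(K'\cap N)(K'\cap\ov B)$. Take it so small that $\psi$ is trivial on $K'\cap N$ and
\begin{equation}\label{eq-contract}
\theta_x^{-1}(K'\cap\ov B)\subset K\qquad\text{whenever }0<|x|\leq1.
\end{equation}
This is possible because $\theta_x^{-1}$ fixes $A$ and multiplies the negative root spaces by positive powers of $x$. Fix $i$ such that $N_i\supset K'\cap N$ and Lemma \ref{lem-CS} applies to $B$ and $K'$. This $i$ is independent of $g$ and $x$.

Both $|R(\cdot,x)|$ and $D$ are bi-$N$-invariant, so we may assume $g=aw$ with $a\in A$. Put
\[\varphi(z)=1_C\big(aw\,\theta_x^{-1}(w^{-1}z)\big),\qquad z\in G.\]
This function is left $N$-invariant, as $\theta_x$ preserves $\ov N$. It is right $(K'\cap\ov B)$-invariant by \eqref{eq-contract}. As in Jacquet's lemma, its average $\varphi'$ over right translations by $K'\cap N$ is then also its average over $K'$. So $\varphi'$ is a function on $N\bs G/K'$. Moreover $\varphi'_i=\varphi_i$, because $K'\cap N\subset N_i\cap\ker\psi$.

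Lemma \ref{lem-CS} now gives $\varphi_i(wn)=0$ for $n\in N-N_i$. In other words, $\varphi(wn)\psi^{-1}(n)$ has integral zero over each left coset of $N_i$ in $N$ other than $N_i$ itself. Changing variables by $\theta_x$, we get
\[|x|^hR(aw,x)=\int_N\varphi(wn)\psi^{-1}(n)\,dn=\int_{N_i}1_C\big(aw\,\theta_x^{-1}(n)\big)\psi^{-1}(n)\,dn.\]
If this is nonzero, then $aw\,\theta_x^{-1}(n)\in C$ for some $n\in N_i$. Since $\delta\asymp1$ on $C$, \eqref{eq-norm} gives
\[D(g)^{-1}=\delta(a)\asymp\delta\big(w\,\theta_x^{-1}(n)\big)^{-1}=\big\|\rho^\vee(x)^{-1}n^{-1}\rho^\vee(x)w^{-1}e\big\|\ll|x|^{-2h}.\]
The last step holds because $N_i$ is compact and the weights of $\rho^\vee$ on $\bigwedge^{\dim N}\fg$ lie in $[-h,h]$.
\end{proof}

\subsection{The proof}\label{sec-proof}

For $x$ close to $1$, let $\sqrt x$ be the square root close to $1$, and put $t_x=(2\rho^\vee)(\sqrt x)\in A$. Conjugation by $t_x$ is $\theta_x$. Fix $d\geq1$ such that, for all $x\in1+\fp^d$, the element $t_x$ is defined, lies in $K$, and fixes $\phi$ under right translation.

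\begin{prop}\label{prop-mean}
Let $\varepsilon>0$. Uniformly in $g\in\Omega$ and $i\geq1$,
\[\int_{1+\fp^d}|\phi_i(gt_x^{-1})|^2\,dx\ \leq\ \|\phi\|_\infty^2\int_{\fp^d}|R(g,y)|^2\,dy\ \ll\ D(g)^{-1+\frac1{2h}-\varepsilon}.\]
Here $dx$ and $dy$ denote the additive Haar measure.
\end{prop}

\begin{proof}
The automorphism $\theta_x$ preserves $N_i$ and its measure. Substituting $t_xnt_x^{-1}$ for $n$ gives
\[\phi_i(gt_x^{-1})=\int_{N_i}\phi(gn)\psi_x^{-1}(n)\,dn.\]
Put $\eta(n)=\int_{\fp^d}\psi_y(n)\,dy$. This is the integral of a character of $\fp^d$, so $\eta\geq0$. Writing $x=1+y$ and expanding the square, we obtain
\begin{align*}
\int_{1+\fp^d}|\phi_i(gt_x^{-1})|^2\,dx
&=\int_{N_i\times N_i}\phi(gn)\ov{\phi(gn')}\,\psi(n^{-1}n')\,\eta(n^{-1}n')\,dn\,dn'\\
&\leq\|\phi\|_\infty^2\int_{N\times N}1_C(gn)1_C(gn')\,\eta(n^{-1}n')\,dn\,dn'\\
&=\|\phi\|_\infty^2\int_{\fp^d}|R(g,y)|^2\,dy.
\end{align*}
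The last integrand is $\ll D(g)^{-1-\varepsilon}$ by Lemma \ref{lem-trivial}(1). By Proposition \ref{prop-vanish}, it vanishes outside a set of measure $\ll D(g)^{1/(2h)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-L1}]
Let $g$ vary in a compact subset of $\Omega$, on which $D\geq\tau>0$, say. If $n\in N$ and $gn\in C$, then $gn\in Nz$ for some $z$ in the compact subset $\{z\in C_0:D(z)\geq\tau\}$ of $\Omega$. Comparing the $N$-coordinates of $gn$ and $z$ in $\Omega\cong B\times N$, we see that $n$ lies in a fixed compact set. Hence $\phi_i(g)=I(g)$ for large $i$, uniformly in $g$. In particular, $I$ is smooth on $\Omega$.

Now let $Q\subset G$ be compact. We may assume $QK=Q$. The set $Q_\tau=\{g\in Q:D(g)<\tau\}$ is stable under right translation by the $t_x$. By the Cauchy--Schwarz inequality and Proposition \ref{prop-mean} with $\varepsilon=1/(4h)$,
\begin{equation}\label{eq-uniform}
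\int_{Q_\tau}|\phi_i(g)|\,dg=\frac1{\Vol(\fp^d)}\int_{Q_\tau}\int_{1+\fp^d}|\phi_i(gt_x^{-1})|\,dx\,dg\ll\int_{Q_\tau}D(g)^{-\frac12+\frac1{8h}}\,dg,
\end{equation}
uniformly in $i$ and $\tau$. By Fatou's lemma, $I$ satisfies the same bound. By Lemma \ref{lem-trivial}(2), the right side is finite and tends to $0$ with $\tau$. On the compact subset $Q-Q_\tau$ of $\Omega$ we have $\phi_i=I$ for large $i$. So $I$ is integrable on $Q$, and $\phi_i\to I$ in $L^1(Q)$.
\end{proof}

\section{Bessel distributions}

In this section, $(\pi,V)$, $\ell_1$ and $\ell_2$ are as in the introduction. We find a Whittaker function to which Theorem \ref{thm-L1} applies locally, and then identify the limit with $B_\pi$.

\subsection{Whittaker functions}

\begin{lem}\label{lem-support}
There is $v\in V$ with $\ell_1(v)\neq0$ such that $W(g)=\ell_1(\pi(g)v)$ has the following property. For every compact $Q\subset G$, there is a compact $\omega\subset A$ with
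\[\{g\in QN:W(g)\neq0\}\subset N\omega K.\]
\end{lem}

\begin{proof}
For $\alpha\in\Delta$, let $P_\alpha=M_\alpha U_\alpha$ be the maximal standard parabolic subgroup such that $U_\alpha$ has image $F_\alpha$ in $N/[N,N]$. Let $V(U_\alpha)$ be the span of the vectors $\pi(u)v'-v'$ with $u\in U_\alpha$ and $v'\in V$. Choose $v_0$ with $\ell_1(v_0)\neq0$, and put
\[v=\int_{N_m}\psi^{-1}(n)\pi(n)v_0\,dn.\]
Then $\ell_1(v)=\Vol(N_m)\ell_1(v_0)\neq0$. Apply Lemma \ref{lem-CS} to the functions $g\mapsto\pi(g)v_0$ with values in $V/V(U_\alpha)$. It allows us to fix $m$ such that, for every $\alpha$,
\begin{equation}\label{eq-jacquet}
\pi(g)v\in V(U_\alpha)\qquad\text{for all }g\notin P_\alpha wN_m.
\end{equation}

Let $g\in QN$ satisfy $W(g)\neq0$, and write $g\in Nak$ with $a\in A$ and $k\in K$. Then $\ell_1(\pi(a)\pi(k)v)\neq0$. We must show that $a$ is bounded. For each $F$-rational character $\chi$ of $G$ we have $|\chi(a)|=|\chi(g)|\asymp1$. So it suffices to prove $|\alpha(a)|\asymp1$ for all $\alpha\in\Delta$.

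There are only finitely many vectors $\pi(k)v$, and some open subgroup $N'$ of $N$ fixes them all. Then $\psi$ must be trivial on $aN'a^{-1}$. As $\psi$ is generic,
\begin{equation}\label{eq-upper}
|\alpha(a)|\ll1\qquad\text{for all }\alpha\in\Delta.
\end{equation}
For the lower bound, fix $\alpha$ and write $P=P_\alpha$.

Suppose $k\notin PwN_m$. By \eqref{eq-jacquet}, $\pi(k)v$ is a finite sum $\sum_s(\pi(u_s)v_s-v_s)$ with $u_s\in U_\alpha$. Fix one such expression for each of the finitely many vectors concerned. Then
\[0\neq\ell_1(\pi(a)\pi(k)v)=\sum_s\big(\psi(au_sa^{-1})-1\big)\,\ell_1(\pi(a)v_s).\]
Since $a$ acts on $F_\alpha$ by $\alpha(a)$, every term vanishes when $|\alpha(a)|$ is small enough. Hence $|\alpha(a)|\gg1$.

Suppose instead that $k=pwn$ with $p\in P$ and $n\in N_m$. Then $p=kn^{-1}w^{-1}$ lies in a fixed compact set. By \eqref{eq-D}, $D_P$ is bounded on $QN$ and $D_P(g)=\delta_P(ap)^{-1}$. Hence $\delta_P(a)\gg1$. But $\delta_P(a)=\prod_{\beta\in\Delta}|\beta(a)|^{c_\beta}$, with all $c_\beta\geq0$ and $c_\alpha>0$. Together with \eqref{eq-upper}, this again gives $|\alpha(a)|\gg1$.
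\end{proof}

\subsection{The regularity}

Given the uniqueness of Whittaker functionals, the result of Lapid and Mao that we need reads as follows. It is proved for all quasi-split groups and all irreducible generic $\pi$.

\begin{thm}[Lapid--Mao, Proposition 2.3 in \cite{LM15}]\label{thm-LM}
There is a constant $c_\pi\neq0$ such that, for all $v\in V$ and $v^\vee\in V^\vee$,
\[\lim_{i\to\infty}\int_{N_i}\langle\pi(n)v,v^\vee\rangle\,\psi^{-1}(n)\,dn=c_\pi\,\ell_1(v)\,\ell_2(v^\vee).\]
\end{thm}

\begin{thm}\label{thm-main}
Let $v$ and $W$ be as in Lemma \ref{lem-support}. The function
\[j_\pi(g)=\frac1{c_\pi\ell_1(v)}\int_NW(gn)\psi^{-1}(n)\,dn,\qquad g\in\Omega,\]
is smooth on $\Omega$ and locally integrable on $G$, and $B_\pi(f)=\int_Gj_\pi(g)f(g)\,dg$ for all $f\in\CS(G)$. In particular, $B_\pi$ is regular.
\end{thm}

\begin{proof}
Rescale $v$ so that $c_\pi\ell_1(v)=1$. Let $Q\subset G$ be compact and open, and take $\omega$ as in Lemma \ref{lem-support}. Put $C=N\omega K$ and $\phi=W\cdot1_C$. The function $\phi$ is right invariant under an open subgroup. It is bounded, because $|W|$ is left $N$-invariant. Since $\phi=W$ on $QN$, we have $\phi_i=W_i$ on $Q$ and $I=j_\pi$ on $Q\cap\Omega$. As $Q$ is arbitrary, Theorem \ref{thm-L1} shows that $j_\pi$ is well defined and smooth on $\Omega$, that it is locally integrable on $G$, and that $W_i\to j_\pi$ locally in $L^1$.

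Let $f\in\CS(G)$, and put $v^\vee_f=\ell_1\circ\pi(f)\in V^\vee$. Let $\mu$ be the probability Haar measure of a compact open subgroup under which $f$ is left invariant. Then $\pi(\mu)v_f=v_f$ and $\ell_1\circ\pi(\mu)\in V^\vee$. By the definition of $v_f$,
\[B_\pi(f)=\langle v_f,\ell_1\circ\pi(\mu)\rangle=\ell_2\big(\ell_1\circ\pi(\mu)\pi(f)\big)=\ell_2(v_f^\vee).\]
Also $\langle\pi(n)v,v_f^\vee\rangle=\int_Gf(g)W(gn)\,dg$. Theorem \ref{thm-LM} therefore gives
\[B_\pi(f)=\lim_{i\to\infty}\int_Gf(g)W_i(g)\,dg=\int_Gf(g)j_\pi(g)\,dg.\qedhere\]
\end{proof}

\begin{remark}\label{rem-Lr}
Let $1\leq r\leq2$. With H\"older's inequality in place of Cauchy--Schwarz, the argument for \eqref{eq-uniform} gives
\[\int_Q|j_\pi(g)|^r\,dg\ll\int_QD(g)^{\frac r2\left(-1+\frac1{2h}-\varepsilon\right)}\,dg\]
for compact $Q=QK$. By Lemma \ref{lem-trivial}(2), $j_\pi$ is locally in $L^r$ whenever $r<2h/(2h-1)$.
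\end{remark}

\end{document}
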